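\documentclass[a4paper,reqno,12pt]{amsproc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\DD{\mathbb{D}}
\def\CC{\mathbb{C}}
\def\Pol{\mathcal{P}}
\def\z{\zeta}
\def\eps{\varepsilon}
\DeclareMathOperator*{\res}{res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Non-injectivity and valence of the complex moment mapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The complex moment mapping sends a univalent polynomial $P$ to the moments of the image of the unit disk. The Jacobian formula of Kuznetsova and Tkachev shows that it is a local diffeomorphism, and its global injectivity has remained an open question. We answer this question in the negative. The largest number of univalent polynomials of degree $n$ with the same moments lies between two exponential functions of $n$, both for real and for complex coefficients. The construction also gives arbitrarily many analytic Jordan domains which satisfy one quadrature identity with positive weights.
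\end{abstract}

\maketitle

\section{Introduction}

Let $\DD$ be the unit disk and let
\begin{equation}\label{p}
P(\z)=a_1\z+\ldots+a_n\z^n,\qquad a_1>0,\quad a_n\ne0,\quad n\ge2.
\end{equation}
The \textit{complex moments} of $P$ are the numbers
$$
M_k(P)=\frac1\pi\int_{\DD}P^k\,|P'|^2\,dA,\qquad k\ge0,
$$
where $dA$ is the area measure. For univalent $P$ they are the moments of the domain $P(\DD)$, and those with $k\geq1$ are conserved by the Hele-Shaw flow \cite{R72}. Since $M_k(P)=0$ for $k\ge n$, the whole sequence is described by the \textit{moment mapping}
$$
\mu(P)=(M_0(P),\ldots,M_{n-1}(P)).
$$
We write $\Pol_n^{\CC}$ for the class of polynomials (\ref{p}) which are univalent in a neighborhood of $\overline\DD$, and $\Pol_n$ for the subclass with real coefficients.

The local behavior of $\mu$ is well understood. Gustafsson \cite{G84} proved that $\mu$ is locally injective. For real coefficients, Kuznetsova and Tkachev \cite{KT} settled a conjecture of Ullemar by showing that
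\begin{equation}\label{Jac}
J(P):=\det d\mu(P)=2a_1^{n(n-1)/2}(na_n)^n\prod_{i\le j}(\z_i\z_j-1),
\end{equation}
where $\z_1,\ldots,\z_{n-1}$ are the zeros of $P'$. For complex coefficients, Tkachev \cite{T} found that the Jacobian is $2a_1^{n^2-n+1}$ times the resultant of $P'(\z)$ and $\z^{n-1}\overline{P'(1/\bar\z)}$; see \cite{GT} for further extensions. Neither Jacobian vanishes when $P'$ has no zeros in $\overline\DD$.

Much less is known globally. Ullemar \cite{Ul} proved that $\mu$ is injective on $\Pol_3$, and the case $n\ge4$ is posed as an open question in \cite{KT}. This is a special case of a long-standing problem \cite{Z,G90}: can two different simply connected domains satisfy the same quadrature identity? Uniqueness is known for domains which are starshaped about a common point \cite{N}, when one domain is a quadrature domain for subharmonic functions \cite{S82}, and when one domain is convex \cite{GS}. Sakai \cite{S78} found two Jordan domains with equal moments, but infinitely many of these moments are nonzero. An example with finitely many is listed as an open problem in \cite{LM}. Low order cases are studied in \cite{AHT}, and uniqueness is still stated as a conjecture in \cite{Gr}.

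Let $N(n)$ and $N_{\CC}(n)$ be the largest number of polynomials in a fibre of $\mu$ on $\Pol_n$ and on $\Pol_n^{\CC}$ respectively. Our main result shows that both numbers grow exponentially.

\begin{theorem}[Valence Theorem]\label{th1}
There is $c>0$ such that for all sufficiently large $n$
$$
2^{cn}\le N(n)\le n(n+1)\binom{n}{\lfloor n/2\rfloor},\qquad
N(n)\le N_{\CC}(n)\le n(n+1)\binom{n}{\lfloor n/2\rfloor}^2 .
$$
The upper bounds hold for every $n\geq 2$.
\end{theorem}

\begin{corollary}\label{cor1}
There is an integer $n_0\ge4$ such that $\mu$ is injective on $\Pol_n$ if and only if $n<n_0$.
\end{corollary}

\begin{proof}
The sequence $N(n)$ is nondecreasing by Lemma~\ref{mono} below. It is unbounded by Theorem~\ref{th1}, and $N(3)=1$ by Ullemar's theorem.
\end{proof}

Our argument gives no numerical value of $c$ or $n_0$. In particular, it does not decide whether $\mu$ is injective on $\Pol_4$.

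Uniqueness also fails for quadrature identities with positive weights.

\begin{theorem}[Positive Weights]\label{th2}
There is an integer $j_1$ with the following property. For every large $k$ there are points $w_0,\ldots,w_{j_1k}$, positive numbers $c_0,\ldots,c_{j_1k}$, and $2^k$ distinct domains $\Omega$ bounded by analytic Jordan curves, such that each $\Omega$ contains the points $w_i$ and
$$
\frac1\pi\int_\Omega f\,dA=\sum_{i=0}^{j_1k}c_if(w_i)
$$
for all integrable analytic functions $f$ in $\Omega$.
\end{theorem}

This answers Question (Q) of \cite{AHT}. Taking for $f$ a branch of $\log(w-w')$ with $w'\notin\Omega$, we see that any two of these domains have the same logarithmic potential outside their union. Thus the exterior inverse problem of potential theory, in the form discussed in \cite{G90,GS}, has a negative answer in the plane.

The same phenomenon occurs for exterior moments.

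\begin{theorem}[Exterior Moments]\label{th3}
There is an integer $j_0$ such that, for every large $k$, there are $2^k$ distinct analytic Jordan curves around the origin for which the numbers
$$
t_j=\frac1{2\pi i}\oint \bar w\,w^{-j}\,dw,\qquad j\ge0,
$$
are the same and vanish for $j>j_0k$.
\end{theorem}

The construction starts from the observation behind Sakai's example \cite{S78}: one can make a hole in a domain without changing its moments by pushing the outer boundary outwards. Doing this at two different places gives two domains whose outer boundaries cross. We join each hole to the outer boundary by a thin channel which lies, together with its mouth, inside the \emph{other} domain. The effect of the channel can then be compensated by a small deformation of that other domain. Finally, we place many such configurations along a large circle and choose one of the two alternatives at each place.

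The tools are classical. The description of quadrature domains by obstacle problems goes back to Sakai \cite{S82}, and we use it in the localized form of \cite{HM,LM}. The regularity argument is due to Caffarelli \cite{C}. Runge approximation was used to produce quadrature domains by Gustafsson \cite{G83}.

\section{Preliminary results}

Let $\bar P(\z)=\sum\bar a_j\z^j$. Stokes' formula gives
\begin{equation}\label{res}
M_k(P)=\res_{\z=0}\,P^k(\z)P'(\z)\bar P(1/\z).
\end{equation}

\begin{lemma}\label{mono}
$N(n+1)\ge N(n)$.
\end{lemma}

\begin{proof}
On real polynomials of degree at most $n+1$ we have $M_n=a_1^{n+1}a_{n+1}$. Hence at a point $P\in\Pol_n$ the Jacobian matrix of $(M_0,\ldots,M_n)$ is block triangular, with determinant $a_1^{n+1}J(P)\ne0$. Suppose that several polynomials in $\Pol_n$ have the moments $(m_0,\ldots,m_{n-1})$. For small $t\ne0$, the inverse function theorem gives near each of them a polynomial with moments $(m_0,\ldots,m_{n-1},t)$. The new polynomials are distinct and have degree $n+1$. They belong to $\Pol_{n+1}$, since univalence near $\overline\DD$ is an open condition.
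\end{proof}

\begin{lemma}\label{upper}
The upper bounds of Theorem~\ref{th1} hold for all $n\ge2$.
\end{lemma}

\begin{proof}
Use $w=P(\z)$ as a local coordinate at the origin. By (\ref{res}), $M_k(P)$ is the coefficient of $w^{-k-1}$ in $\bar P(1/\z)$. Therefore $\mu(P)=(m_0,\ldots,m_{n-1})$ if and only if $\bar P(1/\z)-\sum m_kP(\z)^{-k-1}$ is regular at $0$. Write
$$
P(\z)=s^{-1}\z\,(b_0+b_1\z+\ldots+b_{n-1}\z^{n-1}),\qquad b_0=1,
$$
and let $T_{k,l}(b)$ be the coefficient of $\z^l$ in $(\sum b_i\z^i)^{-k-1}$. The condition becomes
\begin{equation}\label{system}
\bar b_i=\sum_{k=i}^{n-1}m_ks^{k+2}\,T_{k,k-i}(b),\qquad 0\le i\le n-1.
\end{equation}

In the real case we omit the bars. The equivalence of (\ref{system}) with the moment equations then persists for complex values of the unknowns with $s\ne0$. By (\ref{Jac}), each $P\in\Pol_n$ in the fibre gives an isolated complex solution of (\ref{system}).

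Give $s$ the weight $1$ and $b_i$ the weight $(n+1)i$. Then $T_{k,l}$ has weighted degree $(n+1)l$, and the $i$th equation has weighted degree at most $(n+1)\max(i+1,n-i)$. The number of isolated solutions is at most the product of the weighted degrees divided by the product of the weights. Indeed, translate the unknowns so that no isolated solution has a zero coordinate, replace each unknown of weight $\kappa$ by the $\kappa$th power of a new unknown, and apply B\'ezout's inequality. Since
$$
\prod_{i=0}^{n-1}\max(i+1,n-i)=n!\,B,\qquad B=\binom n{\lfloor n/2\rfloor},
$$
we obtain
$$
N(n)\le\frac{(n+1)^n\,n!\,B}{(n+1)^{n-1}(n-1)!}=n(n+1)B.
$$

In the complex case we treat $\bar b_1,\ldots,\bar b_{n-1}$ as independent unknowns, with the same weights as $b_1,\ldots,b_{n-1}$. We add the conjugates of the equations (\ref{system}) with $i\ge1$, which express that $\overline{M_k}=\overline{m_k}$ for $k\ge1$. The relevant solutions are isolated by the formula of \cite{T}, and the bound is multiplied by $(n!\,B/n)/(n-1)!=B$.
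\end{proof}

\section{Envelopes and flat free boundaries}

We write $z=x+iy$, $y_\pm=\max(\pm y,0)$, and work in the half-plane $\Pi=\{y>-2\}$. Its Green function is
$$
G(z,z')=\frac1{4\pi}\log\Bigl(1+\frac{4(y+2)(y'+2)}{|z-z'|^2}\Bigr).
$$
A \textit{source} is a bounded real measurable function $\sigma$ with compact support in $\Pi$. Its Green potential $G^\sigma$ is bounded and of class $C^1$. It satisfies $\Delta G^\sigma=-\sigma$ and
\begin{equation}\label{decay}
G^\sigma(z)=O\bigl((y+2)|z|^{-2}\bigr),\qquad z\to\infty.
\end{equation}

Let $C\subset\Pi$ be an open set containing the strip $-2<y<-1$, and let $Q$ be a bounded continuous function on $C$. We call a subharmonic function on $\Pi$ \textit{admissible} if it is bounded above and does not exceed $Q$ on $C$. Let $H=H[C,Q]$ be the supremum of the admissible functions.

We use the following standard facts about this obstacle problem (see \cite{HM,PSU}). The function $H$ is admissible and is harmonic off $\overline C$. Moreover, $\inf Q\le H\le\sup Q$ and
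\begin{equation}\label{contr}
|H[C,Q]-H[C,Q']|\le\sup_C|Q-Q'|.
\end{equation}
If $a=\Delta Q$ is locally Lipschitz in $C$, then in $C$ the function $u=Q-H$ satisfies
\begin{equation}\label{obst}
u\in C^1,\qquad u\ge0,\qquad \Delta u=a\chi_{\{u>0\}}.
\end{equation}

\begin{lemma}\label{env}
Let $C,C'$ be open sets as above.

{\rm(i)} If $C'\subset C$ and $Q-H[C,Q]$ has a positive lower bound on $C\setminus C'$, then $H[C,Q]$ is harmonic off $\overline{C'}$.

{\rm(ii)} Suppose that $|Q|\le K$ on $C$ and $|Q'|\le K$ on $C'$. Suppose also that in $W=\{|x-x_0|<\ell\}$ the sets $C,C'$ coincide and $|Q-Q'|\le\delta$. Then in $W\cap\Pi$
$$
|H[C,Q]-H[C',Q']|\le\delta+\frac{4K(y+2)}{\ell-|x-x_0|}.
$$
\end{lemma}

\begin{proof}
(i) Put $H=H[C,Q]$ and $H'=H[C',Q]\ge H$. For small $t>0$ the function $(1-t)H+tH'$ is admissible for $(C,Q)$. Hence $H'=H$.

(ii) Put $H=H[C,Q]$ and $H'=H[C',Q']$. Let $\omega$ be the harmonic measure in $\Pi$ of the set $\partial\Pi\setminus W$. Then $\omega\ge1/2$ on the sides of $W$, and $\omega\le(y+2)/(\ell-|x-x_0|)$ in $W$. The function equal to $\max(H,H'-\delta-4K\omega)$ in $W$ and to $H$ elsewhere is admissible for $(C,Q)$. Thus $H'-H\le\delta+4K\omega$ in $W$, and the reverse estimate follows by symmetry.
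\end{proof}

Suppose that (\ref{obst}) holds in a disk $B(z_0,r)$ with $a\ge1/2$. Then
\begin{equation}\label{nondeg}
u\le r^2/8\ \text{ in }B(z_0,r)\quad\Longrightarrow\quad u(z_0)=0,
\end{equation}
by the maximum principle for $u-|z-z_0|^2/8$ in $\{u>0\}$. The next lemma is a version of Caffarelli's directional monotonicity argument \cite{C}.

\begin{lemma}\label{flat}
There is $\eps_0>0$ with the following property. Let (\ref{obst}) hold in $B(z_0,2r)$, and suppose that in this disk, for some unit vector $\nu$,
$$
|a-1|+r|\nabla a|\le\eps_0,\qquad
\bigl|u-\tfrac12\langle z-z_0,\nu\rangle_+^2\bigr|\le\eps_0r^2.
$$
Then $\partial_eu\ge0$ in $B(z_0,r)$ for all unit vectors $e$ with $\langle e,\nu\rangle\ge1/10$. In $B(z_0,r)$ the set $\{u=0\}$ is the region under a Lipschitz graph in the direction $\nu$. The graph has slope less than $1/9$ and lies in the strip $|\langle z-z_0,\nu\rangle|\le r/10$.
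\end{lemma}

\begin{proof}
We may take $z_0=0$, $r=1$, $\nu=i$. The function $u-y_+^2/2$ is bounded by $\eps_0$ and its Laplacian is bounded by $2$. The interior gradient estimate on disks of radius $\sqrt{\eps_0}$ shows that its gradient is $O(\sqrt{\eps_0})$ in $B(0,3/2)$. Hence, for small $\eps_0$, the function $v=20\,\partial_eu-u$ is at least $-1/32$ in $B(0,3/2)$. Also $\Delta v\le-1/2$ where $u>0$, and $v=0$ where $u=0$.

Let $|z_1|<1$ and $u(z_1)>0$. Then $v+|z-z_1|^2/8$ is superharmonic in $\{u>0\}\cap B(z_1,1/2)$ and nonnegative on the boundary of this set. So $v(z_1)\ge0$, which proves the monotonicity. In $B(0,1)$ we have $u>0$ for $y\ge1/10$, and $u=0$ for $y\le-1/10$ by (\ref{nondeg}). The remaining assertions follow.
\end{proof}

\begin{lemma}\label{anal}
Let $u\in C^1$ vanish on one side of a Lipschitz graph and satisfy $\Delta u=1$ on the other side. Then the graph is analytic and $u$ is smooth up to it from each side. Locally $u=d^2/2+O(d^3)$, where $d$ is the distance to the first side.
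\end{lemma}

\begin{proof}
We use the reflection argument of \cite{AS}. The function $S=\bar z-4\partial_z u$ is holomorphic on the second side and equals $\bar z$ on the graph. Let $f$ map the upper half-disk conformally onto a one-sided neighborhood of a point of the graph, with the diameter going into the graph. Then $\overline{S(f(\bar\z))}$ continues $f$ to the lower half-disk. A zero of $f'$ on the diameter would give an interior angle of at least $2\pi$, which is impossible. Thus the graph is analytic and $S$ extends across it. The expansion follows from $u=|\nabla u|=0$ on the graph and $\Delta u=1$.
\end{proof}

\section{States and their stability}

A \textit{state} with source $\sigma$ is a pair $(E,u)$ with the properties below, where $\Omega=\Pi\setminus E$ and $d=\dist(\cdot,E)$.
\begin{enumerate}
\item[(S1)] $E$ is a relatively closed region in $\Pi$ with smooth boundary $\Gamma=\Pi\cap\partial E$. Its interior contains the strip $-2<y\le-1$, and $\Omega$ is connected.
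\item[(S2)] $u\in C^1(\Pi)$, $\Delta u=\chi_\Omega-\sigma$, and $u=0$ on $E$. The function $u-y_+^2/2$ is bounded, and it tends to $0$ as $|x|\to\infty$ uniformly for $y\le1$.
\item[(S3)] Outside a bounded set, $E$ lies below the line $y=1/2$, and $u>0$ at the points of $\Omega$ with $y\le1$.
\item[(S4)] $\sigma$ is Lipschitz near $E$ and vanishes on $E$. Near each point of $\Gamma$ we have $u=d^2/2+O(d^3)$.
\end{enumerate}
The state is \textit{exact} if $E\cap\supp\sigma=\emptyset$. The simplest example is $E=\{y\le0\}$, $u=y_+^2/2$, $\sigma=0$. Note that $u$ may be negative away from $E$.

A \textit{collar} of the state is a set
$$
C=\{d<\rho\}\cup\{|x|>A_0,\ -2<y<1\}.
$$
Here $\rho$ is so small and $A_0$ so large that $\sigma$ is Lipschitz on $C$, $u>0$ on $\overline C\cap\Omega$, and $C$ coincides with the strip $-2<y<1$ for $|x|>A_0$. The closure of a collar can be made to avoid any given compact subset of $\Omega$. For an exact state we always let it avoid $\supp\sigma$.

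Put $Q_\sigma=y^2/2+G^\sigma$. The function $Q_\sigma-u$ is bounded, has Laplacian $\chi_E$, is at most $Q_\sigma$ on $C$, and equals $Q_\sigma$ on $E$. The maximum principle in $\Omega$ gives
\begin{equation}\label{uH}
u=Q_\sigma-H[C,Q_\sigma].
\end{equation}

We call $E'$ an \textit{$\eta$-deformation} of $E$ if it is the image of $E$ under a homeomorphism of $\Pi$ which moves points by at most $\eta$.

\begin{lemma}\label{stab}
Let $(E,u)$ be a state with source $\sigma$ and collar $C$, and let $\eta>0$. There are $\delta>0$ and $A>0$ with the following property. Let $A+3\le\ell\le\infty$. Suppose that $u'$ satisfies (\ref{obst}) with coefficient $a'$ in $C\cap\{|x|<\ell\}$, and that in this set
$$
|u'-u|\le\delta,\qquad |a'-1+\sigma|+|\nabla(a'+\sigma)|\le\delta.
$$
Then in $C\cap\{|x|\le\ell-2,\ y\ge-1\}$ the zero set of $u'$ coincides with an $\eta$-deformation $E'$ of $E$, and $u'\ge\delta$ where $d\ge\eta$. The boundary of $E'$ lies in $\{y>-1\}$ and is locally a Lipschitz graph. For $|x|\ge A$ it is the graph of a function of $x$.
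\end{lemma}

\begin{proof}
By (S2), the function $u$ satisfies the hypotheses of Lemma~\ref{flat} with $\eps_0/2$, $r=1/2$ and $\nu=i$ at all distant points of the real axis. Combining this with (\ref{nondeg}) and (S3), we find $A$ such that, for $|x|\ge A-2$, the curve $\Gamma$ is a graph of slope less than $1/9$. This graph approaches the real axis at infinity. By (S4), the hypotheses also hold with $\eps_0/2$ and a small fixed $r$ at all points of the compact set $\Gamma\cap\{|x|\le A+1\}$, where $\nu$ is the normal pointing into $\Omega$. For small $\delta$, Lemma~\ref{flat} therefore applies to $u'$ in all those disks which lie in $\{|x|<\ell\}$.

Choose a smooth unit vector field $X$ on $\Gamma$ which makes an angle less than $\pi/6$ with the normal and is vertical for $|x|\ge A-1$. For small $\tau\in(0,\eta)$, the map $(z,t)\mapsto z+tX(z)$ is a homeomorphism of $\Gamma\times[-2\tau,2\tau]$ onto a neighborhood of $\Gamma$ in $C\cap\{y>-1\}$. Let $V$ be the image of $\Gamma\times(-\tau,\tau)$.

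By compactness and (S2), $u$ has a positive lower bound on $(C\cap\Omega)\setminus V$. So $u'\ge\delta$ there if $\delta$ is small. The points of $E\setminus V$ with $y\ge-1$ are centers of disks of a fixed radius on which $u=0$. So $u'$ vanishes at these points by (\ref{nondeg}).

By Lemma~\ref{flat}, $u'$ is nondecreasing along each fibre $t\mapsto z+tX(z)$ and in all nearby directions. Hence $u'$ vanishes on this fibre exactly for $t\le h(z)$, where $h$ is continuous and $|h|\le\tau$. If $\ell<\infty$, we extend $h$ by constants for $|x|>\ell-2$. The required homeomorphism is obtained by moving points along the fibres.
\end{proof}

\begin{lemma}\label{pert}
Let $(E,u)$ be a state with source $\sigma$ and collar $C$, and let $\eta>0$. In each of the following cases there is an exact state $(E',u')$ with source $\sigma'$ such that $E'\subset C$ is an $\eta$-deformation of $E$.

{\rm(i)} The given state is exact, $\sigma'$ is a source vanishing near $\overline C$, and $\sup_C|G^{\sigma'-\sigma}|$ is less than a positive constant depending only on the state, $C$ and $\eta$.

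{\rm(ii)} $\sigma'=\sigma+t\beta$, where $\beta\ge0$ is a nonzero smooth source supported off $\overline C$, and $t>0$ is small. In this case $E'$ lies in the interior of $E$.
\end{lemma}

\begin{proof}
We may assume that $\eta<\rho/2$. Put $H=H[C,Q_\sigma]$, $H'=H[C,Q_{\sigma'}]$ and $u'=Q_{\sigma'}-H'$. In both cases $\sigma'=\sigma$ on $C$, and $u'-u$ is small on $C$ by (\ref{contr}) and (\ref{uH}). Lemma~\ref{stab} with $\ell=\infty$ provides $E'$. By (\ref{obst}) and Lemma~\ref{env}(i), $H'$ is harmonic off $E'$.

We claim that $\sigma'$ vanishes near $E'$. This is clear in case (i). In case (ii), the function $H'-tG^\beta$ is admissible for $(C,Q_\sigma)$, so that
$$
v=u'-u=H-H'+tG^\beta\ge0.
$$
In the connected set $\Omega$ we have $\Delta v\le-t\beta$. Hence $v>0$ in $\Omega$, and $u'>0$ in $C\cap\Omega$. If $u'$ vanished at a point of $\Gamma$, then $v$ and $\nabla v$ would both vanish there, contrary to Hopf's lemma. Thus $E'$ lies in the interior of $E$, where $\sigma'=0$. The claim is proved.

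Now put $u'=0$ for $y\le-1$. Properties (S1) and (S4) follow from Lemmas~\ref{stab} and \ref{anal}. To obtain the limit in (S2), apply Lemma~\ref{env}(ii) with $\ell=|x_0|/2\to\infty$. We compare with the obstacle $y^2/2$ on the strip $-2<y<1$, whose envelope is $y_-^2/2$, and use (\ref{decay}). The rest of (S2) and (S3) is immediate.
\end{proof}

\section{Two states with a common source}

Consider two exact states $(E_1,u_1)$ and $(E_2,u_2)$ with the same source $\sigma$. Let $U$ be the \textit{upper component} of $\Pi\setminus(E_1\cup E_2)$, that is, the component containing all points with large $y$. We say that the states are \textit{linked} if $\supp\sigma\subset U$.

\begin{theorem}\label{switch}
There are two linked states such that each of $E_1,E_2$ is bounded by a single curve, and some interior point $z_*$ of $E_1$ does not belong to $E_2$.
\end{theorem}

The main step is the following lemma, which opens a hole.

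\begin{lemma}\label{cut}
Let $(E_1,u_1)$ and $(E_2,u_2)$ be linked. Suppose that $E_1=O\cup D$, where $O$ is bounded by a single curve and $D$ is a closed Jordan domain disjoint from $O\cup E_2$. Let $\gamma$ be a smooth simple arc, disjoint from $E_2$, which lies in $U$ except for its endpoints and meets $\partial O$ and $\partial D$ transversally at these endpoints.

Then for every $\eta>0$ there are linked states $(E_1',u_1')$ and $(E_2',u_2')$ with the following properties. The set $E_2'$ is an $\eta$-deformation of $E_2$. The set $E_1'$ is an $\eta$-deformation of a set $\tilde E\supset E_1$ which is bounded by a single curve and lies in the $\eta$-neighborhood of $E_1\cup\gamma$.
\end{lemma}

\begin{proof}
Choose a thin compact neighborhood $Z$ of $\gamma$ such that $Z\cap E_2=\emptyset$ and $Z\setminus E_1$ is a connected subset of $U$. The sets $\supp\sigma$ and $Z\setminus E_1$ can be joined to the region of large $y$ by finitely many paths in $U$. We may therefore fix a collar $C_2$ of $E_2$ such that $\overline{C_2}$ avoids $Z\cup D$ and both sets lie in the upper component $U_0$ of $\Pi\setminus(E_1\cup\overline{C_2})$.

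Let $\tilde E$ be obtained from $E_1$ by adding a thin band along $\gamma$ and rounding the four corners. The added set $F=\tilde E\setminus E_1$ is relatively compact in the interior of $Z$, and its area can be made as small as we wish. The boundary $\tilde\Gamma$ of $\tilde E$ is a single smooth curve. Put $\tilde\Omega=\Pi\setminus\tilde E$ and $\tilde d=\dist(\cdot,\tilde E)$.

Let $\theta$ be a smooth function, supported in the interior of $Z$, which equals $1$ near $\overline F$. Let $g$ vanish on $\tilde E$, be smooth on the closure of $\tilde\Omega$, and equal $\tilde d^2/2$ near $\tilde\Gamma\cap Z$. Define
$$
\tilde u=(1-\theta)u_1+\theta g,\qquad \tilde\sigma=\chi_{\tilde\Omega}-\Delta\tilde u.
$$
By Lemma~\ref{anal}, $\tilde u$ is smooth up to $\tilde\Gamma$ from the side of $\tilde\Omega$, and $\tilde u=\tilde d^2/2+O(\tilde d^3)$ there. Hence $\Delta\tilde u$ has boundary value $1$ on $\tilde\Gamma$. It follows that $\tilde\sigma$ is Lipschitz near $\tilde E$ and vanishes on $\tilde E$. Thus $(\tilde E,\tilde u)$ is a state with source $\tilde\sigma$, and $\tilde\sigma=\sigma$ off $\supp\theta$.

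The source $\tilde\sigma$ need not be close to $\sigma$, but the two potentials are close outside $Z$. Indeed, $\tilde u-u_1$ is supported in $Z$ and has Laplacian $-\chi_F-(\tilde\sigma-\sigma)$. So it equals the Green potential of $\chi_F+\tilde\sigma-\sigma$, and
\begin{equation}\label{key}
G^{\tilde\sigma-\sigma}=-G^{\chi_F}\qquad\text{in }\Pi\setminus Z\supset C_2.
\end{equation}
The right-hand side tends to zero uniformly as the area of $F$ tends to zero. We fix the band so thin that it is less, in absolute value, than half the constant of Lemma~\ref{pert}(i) for $(E_2,u_2)$, $C_2$ and $\eta$.

Next take a nonzero smooth source $\beta\ge0$ supported high above $\tilde E\cup C_2$, and put $\sigma'=\tilde\sigma+t\beta$ with small $t>0$. Lemma~\ref{pert}(ii), applied to $(\tilde E,\tilde u)$, gives an exact state with source $\sigma'$ such that $E_1'$ lies in the interior of $\tilde E$. Lemma~\ref{pert}(i), applied to $(E_2,u_2)$, gives an exact state with the same source such that $E_2'\subset C_2$.

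It remains to check that these states are linked. The set $D$ is a component of the complement of $U_0$, and the crosscut $\gamma$ joins it to a different component. Hence $U_0\setminus\gamma$ is connected, and so is $U_0\setminus\tilde E$. The latter set avoids $E_1'\cup E_2'$, and therefore lies in the new upper component. The support of $\sigma'$ is contained in the closure of $U_0\setminus\tilde E$ and also avoids $E_1'\cup E_2'$. So it lies in the same component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{switch}]
Let $D_1$ be a closed disk with center $3i$ and small radius $r$. Apply Lemma~\ref{pert}(i) to the state $(\{y\le0\},y_+^2/2)$ with $\sigma'=\chi_{D_1}$. We get an exact state $(O_1,v_1)$. Here Lemma~\ref{flat} applies at every point of the real axis, so $O_1=\{y\le h(x)\}$, where $|h|<1/2$ and $h(x)\to0$ as $|x|\to\infty$.

The function $h$ is not identically zero. Otherwise $v_1-y_+^2/2$ would be harmonic in $\{y>0\}\setminus D_1$ with zero Cauchy data on the real axis, and so would vanish off $D_1$. This is impossible, since the integral of its Laplacian is $-\pi r^2$.

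Choose $x_0$ with $h(x_0)\ne0$, and $b>2$ with $|h(x_0\pm b)|<|h(x_0)|$. Let $O_2,D_2,v_2$ be the translates of $O_1,D_1,v_1$ by $b$. The difference $h(x)-h(x-b)$ has opposite signs at $x_0$ and $x_0+b$. Hence there are points
$$
z_1\in\partial O_1\setminus O_2,\qquad z_2\in\partial O_2\setminus O_1
$$
on the two graphs. Put $E_j=O_j\cup D_j$, so that $\Delta v_j=\chi_{\Pi\setminus E_j}$.

Let $\varphi_j$ vanish on $D_j$ and equal
$$
\frac{s^2-r^2}4-\frac{r^2}2\log\frac sr
$$
outside $D_j$, where $s$ is the distance from the center of $D_j$. Then $\varphi_j-v_j$ is harmonic near $D_j$. Choose $\psi\in C_0^\infty(\{y>2\})$ equal to $\varphi_j-v_j$ near $D_j$ for $j=1,2$. The pairs $(E_j,v_j+\psi)$ are exact states with the common source $-\Delta\psi$. They are linked because $U=\Pi\setminus(E_1\cup E_2)$ is connected.

Join $z_1$ to $\partial D_1$ by a smooth simple arc $\gamma_1$ in $U$, transversal at its ends. The set $U\setminus\gamma_1$ is connected. In it, join $z_2$ to $\partial D_2$ by a smooth simple arc $\gamma_2$ which passes through a point $z_3$ lying higher than all of $E_1\cup E_2\cup\gamma_1$. Prolong $\gamma_2$ slightly into the interiors of $O_2$ and $D_2$, keeping it disjoint from $E_1\cup\gamma_1$.

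Apply Lemma~\ref{cut} to $\gamma_1$ with small $\eta$. Then $E_2'=O_2'\cup D_2'$, and both $D_2'$ and $\gamma_2$ avoid $E_1'$. A subarc of $\gamma_2$ through $z_3$ joins $\partial O_2'$ to $\partial D_2'$ in the new upper component. After a small change it is transversal at its ends. Now apply Lemma~\ref{cut} to this arc, with the two states interchanged and with a smaller $\eta$. Both resulting sets are bounded by single curves, and we may take $z_*=3i$.
\end{proof}

\section{Periodic sources}\label{per}

Fix the states of Theorem~\ref{switch} and their source $\sigma$. Choose $T$ such that $E_1\cup E_2\subset\{y<T-1\}$. Since the states are linked, there is a compact connected set $Z_0\subset U$ which contains $\supp\sigma$ and meets $\{y>T\}$. Choose collars $C_1,C_2\subset\{y<T\}$ whose closures avoid $Z_0$.

For large $L$ and $m\in\mathbb Z$ put $x_m=(m+\frac12)L$ and
$$
\tau_m(z)=x_m+z\quad(m\text{ even}),\qquad \tau_m(z)=x_m-\bar z\quad(m\text{ odd}).
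$$
Then $-\overline{\tau_m(z)}=\tau_{-1-m}(z)$. By (\ref{decay}), the series
$$
q=\sum_{m\in\mathbb Z}G^\sigma\circ\tau_m^{-1}
$$
converges. Its sum is even in $x$, has period $2L$, and satisfies
\begin{equation}\label{tail}
q\circ\tau_m-G^\sigma=O(L^{-2})\qquad\text{for }|x|\le3L/4,\quad y\le T.
\end{equation}

Given a sequence $\eps=(\eps_m)\in\{1,2\}^{\mathbb Z}$, let $C_\eps$ be the open set which coincides with $\tau_m(C_{\eps_m})$ for $|x-x_m|\le L/2$. Far from the origin both collars are the strip $-2<y<1$. So for large $L$ this coincidence extends to $|x-x_m|\le3L/4$. Let $C^*$ be the union of all the sets $C_\eps$. For large $L$ its closure avoids every $\tau_m(Z_0)$.

\begin{lemma}\label{glue}
One can fix $L$ and $\delta>0$ so that the following holds for every $\eps$. Let $Q$ be a smooth function on $C^*$ with
$$
|Q-y^2/2-q|\le\delta,\qquad |\Delta Q-1|+|\nabla\Delta Q|\le\delta,
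$$
and put $H_\eps=H[C_\eps,Q]$. Then there is a simple, locally Lipschitz curve $\Gamma_\eps\subset C_\eps\cap\{y>-1\}$, running from $x=-\infty$ to $x=+\infty$, such that:

{\rm(i)} the zero set of $Q-H_\eps$ in $C_\eps\cap\{y\ge-1\}$ is the closed region between the line $y=-1$ and $\Gamma_\eps$;

{\rm(ii)} $H_\eps$ is harmonic above $\Gamma_\eps$;

{\rm(iii)} $\tau_m(z_*)$ lies below $\Gamma_\eps$ if and only if $\eps_m=1$.
\end{lemma}

\begin{proof}
Take $\eta$ less than half the widths $\rho$ of the two collars, and less than the distances from $z_*$ to $\partial E_1$ and to $E_2$. Let $\delta_1$ and $A$ serve in Lemma~\ref{stab} for both states.

For $\delta\le1$, the function $Q$ is bounded independently of $L$. We apply Lemma~\ref{env}(ii) with $\ell=3L/4$ and use (\ref{uH}) and (\ref{tail}). This gives
$$
|(Q-H_\eps)\circ\tau_m-u_{\eps_m}|\le2\delta+K_1/L\qquad\text{in }C_{\eps_m}\cap\{|x|<5L/8\},
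$$
where $K_1$ does not depend on $L,m,\eps$ or $Q$. Take $\delta=\min(1,\delta_1/4)$ and $L$ large. Then Lemma~\ref{stab} applies with $\ell=5L/8$ for every $m$.

In each strip $|x-x_m|\le5L/8-2$ the free boundary is thus a single simple arc, and it is a graph over the real axis for $|x-x_m|\ge A$. Consecutive strips overlap only where the arcs are graphs. So the arcs join into one curve, and (i) and (iii) follow. Finally, $Q-H_\eps\ge\delta_1$ at those points of $C_\eps$ in the $m$th strip whose distance from $\tau_m(E_{\eps_m})$ is at least $\eta$. Hence (ii) follows from (\ref{obst}) and Lemma~\ref{env}(i).
\end{proof}

From now on $L$ and $\delta$ are fixed. Put $\kappa_j=\pi j/L$. For $y<y'$, the periodic Green function $G_L(z,z')=\sum_mG(z,z'+2mL)$ has the Fourier expansion
\begin{equation}\label{four}
G_L(z,z')=\frac{y+2}{2L}+\sum_{j\ge1}\frac{e^{-\kappa_j(y'+2)}}{\pi j}\sinh\bigl(\kappa_j(y+2)\bigr)\cos\kappa_j(x-x').
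\end{equation}

\begin{lemma}\label{runge}
There is a function
\begin{equation}\label{p0}
p_0=\alpha_0(y+2)+\sum_{j=1}^{j_0}\alpha_j\sinh\bigl(\kappa_j(y+2)\bigr)\cos\kappa_jx,\qquad \alpha_j\in\mathbb R,
\end{equation}
such that $|p_0-q|\le\delta/4$ on $C^*$.
\end{lemma}

\begin{proof}
Modulo $2L$, the set $\overline{C^*}$ is compact. Let $\lambda$ be a real measure on it which annihilates $y+2$ and all the functions $\sinh(\kappa_j(y+2))e^{i\kappa_jx}$. The potential $\int G_L(z,z')\,d\lambda(z)$ is harmonic for $z'\in\Pi\setminus\overline{C^*}$, and by (\ref{four}) it vanishes for $y'>T$. By unique continuation it vanishes on every $\tau_m(Z_0)$, and in particular on $\tau_m(\supp\sigma)$. Fubini's theorem gives $\int q\,d\lambda=0$.

By the Hahn--Banach theorem, $q$ is a uniform limit on $C^*$ of real linear combinations of these functions. Since $q$ and $C^*$ are invariant under $x\mapsto-x$, we may take the even parts of the combinations.
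\end{proof}

\section{Proofs of Theorems~\ref{th1}, \ref{th2} and \ref{th3}}

For a positive integer $k$ put $R=kL/\pi$ and
$$
w=Re^{iz/R},\qquad Y=\frac{R^2}4\Bigl(e^{-2y/R}-1+\frac{2y}R\Bigr)=\frac{|w|^2-R^2}4-\frac{R^2}2\log\frac{|w|}R.
$$
As $k\to\infty$, we have $Y\to y^2/2$, $\Delta_zY=e^{-2y/R}\to1$ and $\nabla\Delta_zY\to0$, uniformly for $-2\le y\le T$.

Let $p$ be a function on $\Pi$, even in $x$ and of period $2L$, which is harmonic for $y\le T$ and satisfies $|p-q|\le\delta/2$ on $C^*$. For large $k$, Lemma~\ref{glue} applies to $Q=Y+p$. We use the $2^k$ sequences $\eps$ with
$$
\eps_{m+2k}=\eps_m,\qquad \eps_{-1-m}=\eps_m.
$$
For these sequences, $H_\eps$ and $\Gamma_\eps$ are invariant under $x\mapsto x+2\pi R$ and $x\mapsto-x$. Hence the region above $\Gamma_\eps$ is mapped onto $\Omega_\eps\setminus\{0\}$, where $\Omega_\eps$ is a Jordan domain in the $w$-plane which is symmetric in the real axis. Each $\Omega_\eps$ contains the disk $|w|<Re^{-T/R}$. By Lemma~\ref{glue}(iii), these $2^k$ domains are distinct.

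As a function of $w$, $H_\eps$ is bounded and harmonic in $\Omega_\eps\setminus\{0\}$, so it is harmonic in $\Omega_\eps$. The function $u=Q-H_\eps$ is of class $C^1$ near $\partial\Omega_\eps$. It vanishes on the outer side of this curve and satisfies $\Delta_wu=1$ on the inner side. By Lemma~\ref{anal}, the curve is analytic. Moreover,
\begin{equation}\label{S}
S_\eps(w):=\bar w-4\partial_wu=\frac{R^2}w-4\partial_wp+4\partial_wH_\eps
\end{equation}
equals $\bar w$ on $\partial\Omega_\eps$.

In both choices of $p$ below, $\partial_wp$ is meromorphic in $\Omega_\eps$, with its poles in $|w|<Re^{-T/R}$. Stokes' formula then gives, for every polynomial $f$,
\begin{equation}\label{quad}
\frac1\pi\int_{\Omega_\eps}f\,dA=\frac1{2\pi i}\oint_{\partial\Omega_\eps}fS_\eps\,dw=\sum\res\, f(w)\Bigl(\frac{R^2}w-4\partial_wp\Bigr).
\end{equation}
The right-hand side does not depend on $\eps$. By the density of polynomials, (\ref{quad}) extends to all integrable analytic functions in $\Omega_\eps$.

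\begin{proof}[Proof of Theorem~\ref{th1}]
Take $p=p_0$. Since $e^{i\kappa_jz}=(w/R)^{jk}$, the function (\ref{p0}) is a linear combination of $1$, $\log|w|$ and $\operatorname{Re}w^{\pm jk}$ with $1\le j\le j_0$. So the only singularity of $S_\eps$ in $\Omega_\eps$ is a pole at the origin. Its order $n'\le j_0k+1$ does not depend on $\eps$.

Let $P_\eps:\DD\to\Omega_\eps$ be the conformal map with $P_\eps(0)=0$ and $P_\eps'(0)>0$. It is univalent near $\overline\DD$ because the boundary is an analytic Jordan curve. Its Taylor coefficients are real by symmetry. The formula
$$
P_\eps(\z)=\overline{S_\eps\bigl(P_\eps(1/\bar\z)\bigr)},\qquad|\z|>1,
$$
continues it to an entire function with a pole of order $n'$ at infinity. Thus the $P_\eps$ are $2^k$ distinct real univalent polynomials of degree $n'$, and they have the same moments by (\ref{quad}). In particular $n'\geq2$ and $N(n')\ge2^k$.

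Given a large $n$, take $k=\lfloor(n-1)/j_0\rfloor$. Lemma~\ref{mono} gives
$$
N(n)\ge2^{\lfloor(n-1)/j_0\rfloor}.
$$
The inequality $N(n)\le N_\CC(n)$ is trivial, and the upper bounds are Lemma~\ref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
By (\ref{four}) there is an even trigonometric polynomial $\phi$ of period $2L$ such that
$$
p_0(z)=\int_0^{2L}G_L\bigl(z,x'+i(T+1)\bigr)\,\phi(x')\,dx',\qquad y\le T.
$$
The density $1$ produces the function $y+2$ in the same way. Choose a constant $\lambda$ with $\phi+\lambda>0$, and replace the integral with density $\phi+\lambda$ by a Riemann sum. For large $j_1$ we obtain a function
$$
p(z)=\sum_{l=1}^{j_1}\lambda_l\,G_L\Bigl(z,\frac{2Ll}{j_1}+i(T+1)\Bigr)-\lambda(y+2),\qquad\lambda_l>0,
$$
which is even in $x$ and satisfies $|p-p_0|\le\delta/4$ for $y\le T$. The function $p$ does not depend on $k$.

In the $w$-plane, the $l$th term of the sum is bounded near $0$ and has $k$ logarithmic poles on the circle $|w|=Re^{-(T+1)/R}$. It contributes a simple pole with residue $\lambda_l/\pi$ to $-4\partial_wp$ at each of them. The term $-\lambda(y+2)$ contributes $-2\lambda R/w$. Hence (\ref{quad}) is an identity with $j_1k$ positive weights $\lambda_l/\pi$, and with the weight $R^2-2\lambda R$ at the origin. The last weight is positive for large $k$.
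\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
Take $p=p_0$ and repeat the construction with
$$
w=Re^{-iz/R},\qquad Y=\frac{R^2}4\Bigl(e^{2y/R}-1-\frac{2y}R\Bigr).
$$
The expression of $Y$ in terms of $w$ is unchanged. The region above $\Gamma_\eps$ now corresponds to the exterior of an analytic Jordan curve around $0$. The function (\ref{S}) is holomorphic in this exterior and equals $\bar w$ on the curve. So $t_j$ is the coefficient of $w^{j-1}$ in its Laurent series at infinity.

Since $H_\eps$ is bounded and harmonic near infinity, $\partial_wH_\eps=O(w^{-2})$. Thus the numbers $t_j$, $j\ge0$, are determined by $R^2/w-4\partial_wp_0$. They do not depend on $\eps$, and they vanish for $j>j_0k$.
\end{proof}

\begin{remark}
Theorem~1.1(iii) of \cite{AHT} quotes the following criterion. If a positive measure of mass $m$ is supported in a disk of radius $r$ with $r^2<m$, then its solid quadrature domains are quadrature domains for subharmonic functions. This would imply uniqueness, and the measures in Theorem~\ref{th2} do satisfy $r^2<m$. However, the criterion is not valid with this constant. The image of $\DD$ under $\z+\z^5/5$ is a quadrature domain for the positive measure $(6+2r^{-4}\cos4\theta)\,d\theta/(10\pi)$ on $|w|=r$, whenever $3^{-1/4}<r<4/5$. Here $r^2<m=6/5$. Yet the domain has cusps outside the convex hull of the support, which is impossible for a subharmonic quadrature domain, as recalled in \cite[Section~1]{AHT}.
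\end{remark}

\end{document}
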